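\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathbf{g}}

\title[Jets and Sections of Adjoint Line Bundles]{Jets and Sections of Adjoint Line Bundles on Projective $n$-folds}
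\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C20; Secondary 14F18, 13A35}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n$. We prove that $K_X+tL$ separates $s$-jets outside a closed subset of codimension at least two whenever $t\geq n(s+1)+1$, and that $h^0(K_X+tL)\geq (t-n)^nL^n/n!$ for all $t\geq n$.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are defined over $\mathbb C$, apart from the reductions to positive characteristic that appear in Sections \ref{Sec-Frobenius} and \ref{Sec-proof}. Line bundles are written additively.

Let $X$ be a smooth projective variety of dimension $n$ and $L$ an ample line bundle on $X$. A basic problem is to decide how much can be said about $|K_X+tL|$ in terms of $n$ and $t$ alone. For global generation, Angehrn and Siu \cite{AS} found a bound on $t$ that is quadratic in $n$, and Han \cite{Han} found a linear one. Fujita's optimal bound $t\geq n+1$ was recently obtained in \cite{OAI}. We consider two further questions: how many jets $K_X+tL$ separates, and how many sections it has.

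A line bundle $M$ \emph{separates $s$-jets} at $x$ if $H^0(X,M)\to M\otimes\O_X/\m_x^{s+1}$ is surjective. For adjoint bundles this is usually studied through the Seshadri constant $\varepsilon(L;x)=\inf_{C\ni x}(L\cdot C)/\mult_xC$. The expected bound is the following (see \cite[Section 5.2]{Laz}).

\begin{conj}[Ein--Lazarsfeld]\label{conj:EL}
At a very general point $x\in X$ one has $\varepsilon(L;x)\geq1$.
\end{conj}

It would follow that $K_X+tL$ separates $s$-jets at a general point once $t\geq n+s+1$. Thus, for fixed $s$, a bound linear in $n$ is predicted. Ein, K\"uchle and Lazarsfeld \cite{EKL} proved a quadratic one.

\begin{theorem}[Ein--K\"uchle--Lazarsfeld]\label{thm:EKL}
At a very general point $x\in X$ one has $\varepsilon(L;x)\geq 1/n$. Consequently $K_X+tL$ separates $s$-jets at a general point for $t>n(n+s)$.
\end{theorem}

Nakamaye \cite{Nak} improved the constant $1/n$ by a term of order $1/n^2$, which leaves the bound for jets quadratic. The linear bounds in \cite{Han} concern base points and separation of points. For $s\geq2$, we know of no earlier bound that is better than quadratic in $n$.

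As for the number of sections, the Riemann--Roch type inequalities of Koll\'ar and Matsusaka \cite{KM} have error terms that depend on $K_X\cdot L^{n-1}$. Fukuma has proposed a uniform bound, and has proved it in low dimensions (see \cite{Fuk07,Fuk21}).

\begin{conj}[Fukuma]\label{conj:Fukuma}
For every $t\geq n+1$ one has $h^0(K_X+tL)\geq\binom{t-1}{n}$.
\end{conj}

In this paper we establish the linear bound for jets of every order. It holds not only at a general point of $X$, but at a general point of every divisor. Precisely, we prove that
\[
K_X+tL\ \text{ separates $s$-jets outside codimension two if }\ t\geq n(s+1)+1
\]
(Theorem \ref{thm:jets}). It follows that $\varepsilon(L;x)\geq1/n$ outside countably many subvarieties of codimension at least two (Corollary \ref{cor:Seshadri}). The same method extends Riemann's inequality for curves to all dimensions:
\[
h^0(K_X+tL)\ \geq\ \frac{(t-n)^n}{n!}\,L^n\qquad\text{for all }t\geq n
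\]
(Theorem \ref{thm:Riemann}), and the shift by $n$ is optimal. For $L^n\geq 2$, this proves Conjecture \ref{conj:Fukuma} for all but finitely many pairs $(t,L^n)$ in each dimension (Corollary \ref{cor:Fukuma}). We do not prove Conjecture \ref{conj:EL}, nor the remaining cases of Conjecture \ref{conj:Fukuma}.

The proof has two parts. First we construct, at any point, a klt divisor proportional to $L$, with factor at most slightly more than $n$, whose deficit is arbitrarily small. For this we adapt the minimization argument of \cite{OAI}. We then reduce modulo $p$. A divisor with small deficit gives a section that generates the socle of $\O_x/\m_x^{[q]}$. At one point this is a single vector in a space of dimension $q^n$. The main observation is that, when $x$ is allowed to move, reaching the socle forces the sections to reach the whole space.

Section \ref{Sec-deficit} constructs the divisors with small deficit. Section \ref{Sec-Frobenius} treats Frobenius direct images. The main theorems are proved in Section \ref{Sec-proof}.

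\section{Divisors with Small Deficit}\label{Sec-deficit}

In this section only, $X$ is an integral projective variety of dimension $n\geq 1$, possibly singular, and $L$ is an ample line bundle. We fix a smooth open subset $X_0\subset X$, an effective $\mathbb Q$-divisor $\Delta$ on $X_0$ such that $(X_0,\Delta)$ is klt, and a closed point $x\in X_0$. We also fix $e\geq2$ such that $H=eL$ is very ample, and write $V_k=H^0(X,kH)$ and $N_k=\dim V_k$.

The following invariant is due to Ein \cite{Ein} and Helmke \cite{Hel}; see also \cite[Section 2]{YZ}.

\begin{Def}
If $(X_0,B)$ is log canonical at $x$, the \emph{deficit} of $B$ at $x$ is $\df_x(B)=\lct_x((X_0,B);\m_x)$.
\end{Def}

A \emph{divisorial order} is a positive real multiple $v$ of the order of vanishing along a prime divisor over $X_0$. We write $a(v)$ for its log discrepancy with respect to $(X_0,\Delta)$, scaled by the same factor. Centers are always closed subsets.

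\begin{Def}
Let $\pi:Y\to X_0$ be proper and birational with $Y$ smooth, and let $y\in Y$ be a closed point over $z$. Let $y_1,\dots,y_n$ be regular parameters at $y$ such that $K_{Y/X_0}-\pi^*\Delta=\sum(a_i-1)\dv(y_i)$ near $y$. Give $y_i$ a real weight $u_i\geq0$. For a nonzero section $g$ of a line bundle, let $v(g)$ be the least weight of a monomial in the Taylor series of $\pi^*g$ at $y$, and put $a(v)=\sum u_ia_i$. We call $v$ a \emph{monomial order at $z$}.
\end{Def}

The numbers $a(v)$ and $v(g)$ are continuous in the weights. If all the weights are positive and rational, then $v$ is a divisorial order with center $\{z\}$.

Fix a real number $\lambda>0$. Following \cite{OAI}, for a basis $\g=(g_1,\dots,g_{N_k})$ of $V_k$, $k\geq1$, we put
\[
\Phi_k(v,\g)=\frac1{N_k}\sum_i\exp\Big(a(v)-\frac\lambda k\,v(g_i)\Big),
\qquad f_k(z)=\inf\Phi_k(v,\g).
\]
The infimum is over all bases and all divisorial orders whose center contains $z\in X_0$. By continuity, $\Phi_k(v,\g)\geq f_k(z)$ for every monomial order $v$ at $z$. Taking all weights zero gives $f_k(z)\leq1$.

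\begin{lemma}\label{lem:attain}
For each $z\in X_0$ there are a basis $\g$ of $V_k$, a log resolution $\pi:Y\to X_0$ of $\Delta+\sum\dv(g_i)$ with normal crossing divisor $\sum E_j$, a set of indices $J$ (possibly empty), and positive numbers $u_j$, $j\in J$, with the following property. The intersection $\bigcap_{j\in J}E_j$ has a point over $z$, and the monomial order $v$ at this point with weight $u_j$ on $E_j$ for $j\in J$, and all other weights zero, satisfies $\Phi_k(v,\g)=f_k(z)$.

Moreover, for fixed $k$ the tuple $(a(v),v(g_1),\dots,v(g_{N_k}))$ can be taken from a finite set independent of $z$.
\end{lemma}

\begin{proof}
For each basis choose a log resolution, and put $a_j=a(\ord_{E_j})>0$ and $b_{ij}=\ord_{E_j}(g_i)$. The bases form an algebraic family. By generic resolution and Noetherian induction, we may arrange that only finitely many arrays $(a_j,b_{ij})$ occur.

Let $w$ be a divisorial order whose center contains $z$. Put $u_j=w(E_j)$ and $J=\{j:u_j>0\}$. Then $\bigcap_{j\in J}E_j$ meets $\pi^{-1}(z)$. We have $w(g_i)=\sum u_jb_{ij}$, and $a(w)\geq\sum u_ja_j$ because $(Y,\sum E_j)$ is log canonical. Hence $f_k(z)$ is the infimum of
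\[
\frac1{N_k}\sum_i\exp\Big(\sum_{j\in J}u_j\big(a_j-\tfrac\lambda k\,b_{ij}\big)\Big),\qquad u\in\mathbb R_{\geq0}^J,
\]
over all bases and all $J$ for which $\bigcap_{j\in J}E_j$ meets $\pi^{-1}(z)$. Only finitely many functions of $u$ appear, even as $z$ varies. Each of them is proper, since some $g_i$ does not vanish at $z$, and for that $i$ we have $b_{ij}=0$ for all $j\in J$. So each attains its minimum. Fix one minimizer for each function and discard the indices with $u_j=0$.
\end{proof}

The first part of the next lemma is a variant of the semicontinuity used in \cite{OAI}. The second uses the summation formula for multiplier ideals in the manner of Xu and Zhuang \cite{XZ}.

\begin{lemma}\label{lem:compare}\leavevmode
\begin{enumerate}
\item One has $f_k(z)\geq f_k(x)$ for all $z$ in a classical neighborhood of $x$.
\item If $v,w$ are monomial orders at $x$ and $\g$ is a basis of $V_k$, then
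\[
f_k(x)\leq\frac1{N_k}\sum_i\exp\Big(a(v)+a(w)-\frac\lambda k\big(v(g_i)+w(g_i)\big)\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a criterion. Let $\g$ be a basis and let $\alpha,r_1,\dots,r_{N_k}\geq0$. For rational numbers $\alpha'>\alpha$ and $0<r_i'<r_i$ (one for each $i$ with $r_i>0$), choose a sufficiently divisible $M$ and let $\mathfrak a(\g)$ be the ideal generated by the $g_i^{M/r_i'}$. Suppose that, for all such choices, $(X_0,\Delta,\mathfrak a(\g)^{\alpha'/M})$ is not klt at $x$. Then there is a divisorial order $v'$, with center containing $x$, such that $v'(\mathfrak a(\g))=M$ and $a(v')\leq\alpha'$. It satisfies $v'(g_i)\geq r_i'$. Letting $\alpha'\to\alpha$ and $r_i'\to r_i$, we obtain
\begin{equation}\label{eq:criterion}
f_k(x)\leq\frac1{N_k}\sum_i\exp\Big(\alpha-\frac\lambda k\,r_i\Big).
\end{equation}
If all $r_i$ are zero, \eqref{eq:criterion} holds because $f_k\leq1$, so we may ignore that case.

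(1) Suppose that $z_\nu\to x$ and $f_k(z_\nu)<f_k(x)$. Take $(v_\nu,\g_\nu)$ as in Lemma \ref{lem:attain}. After passing to a subsequence and reordering, the numbers $\alpha=a(v_\nu)$ and $r_i=v_\nu(g_{\nu,i})$ are independent of $\nu$, and $r_1\geq r_2\geq\cdots$. Apply the Gram--Schmidt process to $\g_\nu$ for a fixed Hermitian metric on $V_k$. This preserves the inequalities $v_\nu(g_{\nu,i})\geq r_i$, and we may now assume that $\g_\nu$ converges to a basis $\g$. The triple $(X_0,\Delta,\mathfrak a(\g_\nu)^{\alpha'/M})$ is not klt at $z_\nu$. Failure to be klt is a closed condition in families (\cite{DK}, \cite[Section 9.5.D]{Laz}), so the criterion applies to $\g$. The right side of \eqref{eq:criterion} equals $f_k(z_\nu)$, a contradiction.

(2) Take $\alpha=a(v)+a(w)$ and $r_i=v(g_i)+w(g_i)$. The summation formula \cite{Tak,JM} states that
\[
\mathcal J\big(\Delta,({\textstyle\sum}\,\mathfrak a_i)^c\big)=\sum_{c_i\geq0,\ \sum c_i=c}\mathcal J\big(\Delta,{\textstyle\prod}\,\mathfrak a_i^{c_i}\big).
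\]
If $(X_0,\Delta,\mathfrak a(\g)^{\alpha'/M})$ were klt at $x$, one of the summands would be trivial at $x$. So there would be $c_i\geq0$ with $\sum c_i=\alpha'$ such that $\Delta+\sum(c_i/r_i')\dv(g_i)$ is klt at $x$. Testing with $v$ and with $w$, and adding, gives $\alpha\geq\sum c_ir_i/r_i'\geq\alpha'$. This is false, so the criterion applies.
\end{proof}

We need two elementary estimates. The point of the first is that it is uniform in $W$.

\begin{lemma}\label{lem:restrict}
For every $\eta\in(0,1)$ there is an integer $l\geq 1$ such that, for every subvariety $W\subset X$ of dimension $d\geq1$, the map $V_l\to H^0(W,lH|_W)$ has rank at least $\big((1-\eta)e(l+n)\big)^d/d!$.
\end{lemma}

\begin{proof}
In the embedding given by $H$, the degree of $W$ is $e^d(L^d\cdot W)\geq e^d\geq2$. A general projection maps $W$ birationally onto a hypersurface of the same degree in $\mathbb P^{d+1}$. So for $l\geq e^n$ the rank is at least
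\[
\binom{l+d+1}{d+1}-\binom{l+d+1-e^d}{d+1}=\frac{(el)^d}{d!}+O(l^{d-1}),
\]
and this expression depends on $W$ only through $d$.
\end{proof}

For $\gamma\in\mathbb R_{\geq0}^d$ we write $|\gamma|$ for the sum of its coordinates.

\begin{lemma}\label{lem:moment}
Let $B$ and $\Gamma_j$, $j\geq0$, be finite subsets of $\mathbb Z_{\geq0}^d$. Let $h\geq1$ and $\beta>0$. Assume that $\#B\geq\beta^d/d!$ and that $\Gamma_j+B+\{0,1\}^d\subset\Gamma_{j+h}$ for all $j$. Then
\[
\sum_{\gamma\in\Gamma_k}\Big(|\gamma|+\frac d2\Big)\geq d\beta\sum_{1\leq i\leq k/h}\#\Gamma_{k-ih}.
\]
\end{lemma}

\begin{proof}
Put $Q=[0,1]^d$ and $\rho_j=(d!\,\#\Gamma_j)^{1/d}$. We have $(\Gamma_j+Q)+(B+Q)\subset\Gamma_{j+h}+Q$. If $\Gamma_j\neq\emptyset$, the Brunn--Minkowski inequality gives $\rho_{j+h}\geq\rho_j+\beta$. Hence in all cases
\[
\rho_{j+h}^{d+1}-\rho_j^{d+1}\geq(d+1)\beta\rho_j^d=(d+1)!\,\beta\,\#\Gamma_j.
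\]
The left side of the assertion is the integral of $|\xi|$ over $\Gamma_k+Q$. Among subsets of $\mathbb R_{\geq0}^d$ of the same volume, this integral is least for the simplex $\{|\xi|\leq\rho_k\}$, where it equals $d\rho_k^{d+1}/(d+1)!$. Now sum the displayed inequality over $j=k-h,k-2h,\dots$.
\end{proof}

We come to the main result of the section. For $\Delta=0$, the construction in \cite{Han} gives it with $1.776\ldots n$ in place of $n$. The comparison of a first variation with Brunn--Minkowski in Step 2 is the idea of \cite{OAI}, and it works at the level $n+1$. Step 3 lowers this to $n$.

\begin{prop}\label{prop:deficit}
For all $c>n$ and $\delta>0$ there is an effective $\mathbb Q$-Cartier $\mathbb Q$-divisor $G\sim_{\mathbb Q}c'L$, with $c'<c$, such that $(X_0,\Delta+G)$ is klt at $x$ and $\df_x(\Delta+G)<\delta$.
\end{prop}

\begin{proof}
Choose $\eta>0$ small and then $\lambda$, with $e\lambda$ close to $n+1$, such that
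\begin{equation}\label{eq:parameters}
(1-\eta)^3e\lambda>n+1,\qquad e\lambda\Big(1-\frac{(1-\eta)^2}{n+1}\Big)<c.
\end{equation}
Let $l$ be as in Lemma \ref{lem:restrict}.

\smallskip
\noindent\emph{Step 1. Choice of the degree.} The numbers $f_j(x)$ lie in $(0,1]$. There are $j_0\geq1$ and arbitrarily large $k$ such that
\[
f_j(x)\geq(1-\eta)f_k(x)\qquad\text{for }j_0\leq j\leq k.
\]
Indeed, if $\liminf f_j(x)>0$, take $j_0$ large and $k$ in a subsequence realizing the lower limit. Otherwise take $j_0=1$ and any $k$ at which the sequence reaches a new minimum. Since $N_j\sim H^nj^n/n!$, we may fix such a $k$ so large that
\[
h\sum_{i\geq1,\ k-ih\geq j_0}N_{k-ih}\geq(1-\eta)\frac{kN_k}{n+1}\qquad\text{for }h=1\text{ and }h=l+n,
\]
and, by \eqref{eq:parameters}, so large that
\begin{equation}\label{eq:large}
\frac k\lambda+\frac12<(1-\eta)^3\frac{ek}{n+1}.
\end{equation}
By Lemma \ref{lem:compare}(1), there is a classical neighborhood $U$ of $x$ on which $f_j\geq f_j(x)$ for all $1\leq j\leq k$.

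Let $v$ be a monomial order. A basis of $V_j$ is \emph{adapted} to $v$ if each subspace $\{g:v(g)\geq r\}$ is spanned by basis vectors. Put
\[
\theta_j=\sum_g\exp\Big(-\frac\lambda k\,v(g)\Big),
\]
where $g$ runs over an adapted basis of $V_j$. This does not depend on the adapted basis, and any other basis gives a sum at least as large.

Suppose that $v$ is a monomial order at a point of $U$ and that $\Phi_k(v,\g)=f_k(x)$ for some basis. Then the same equality holds for every adapted basis, so $\theta_k=N_kf_k(x)\exp(-a(v))$. For $j_0\leq j\leq k$ we have $\lambda/k\leq\lambda/j$, and therefore
\[
\theta_j\geq N_jf_j(x)\exp(-a(v))\geq(1-\eta)\frac{N_j}{N_k}\theta_k.
\]
Consequently
\begin{equation}\label{eq:theta}
h\sum_{1\leq i\leq k/h}\theta_{k-ih}\geq(1-\eta)^2\frac{k\,\theta_k}{n+1}\qquad\text{for }h=1\text{ and }h=l+n.
\end{equation}

\smallskip
\noindent\emph{Step 2. The minimizer is centered at $x$.} Apply Lemma \ref{lem:attain} at $x$. Let $y_0$ be the point over $x$ that it provides, and let $Z$ be the component of $\bigcap_{j\in J}E_j$ through $y_0$ (so $Z=Y$ if $J=\emptyset$). Let $W$ be the closure of $\pi(Z)$ in $X$. We claim that $W=\{x\}$.

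Suppose that $d=\dim W\geq1$. Choose $y\in Z$ classically close to $y_0$, so that $z=\pi(y)\in U$. We may take $y$ general enough that it lies on no $E_j$ with $j\notin J$, that $W$ is smooth at $z$, and that $Z\to W$ is smooth at $y$. Choose $\sigma_0,\dots,\sigma_d\in V_1$ with $\sigma_0(z)\neq0$ such that the functions $\tau_i=\sigma_i/\sigma_0$, $1\le i\le d$, restrict to regular parameters of $W$ at $z$. Local equations of the $E_j$, $j\in J$, together with $\tau_1,\dots,\tau_d$, extend to a system of regular parameters at $y$. Let $v$ be the monomial order at $y$ with weight $u_j$ on $E_j$ and all other weights zero. It has the same log discrepancy and the same values on $\g$ as the order at $y_0$. Thus $\Phi_k(v,\g)=f_k(x)$, and \eqref{eq:theta} holds for $v$.

Expand sections of $jH$ at $y$ in the frame $\sigma_0^j$. Write exponents as $(b,\gamma)$, where $\gamma\in\mathbb Z_{\geq0}^d$ is the exponent of $\tau$. The $v$-weight of a monomial depends only on $b$; call it $v(b)$. Order the monomials first by $v(b)$, then by $|\gamma|$, and then lexicographically. This is a well-ordering compatible with multiplication, so each nonzero section has a least, or initial, exponent. Let $\Gamma_j(b)$ be the set of $\gamma$ such that $(b,\gamma)$ is the initial exponent of an element of $V_j$. Representatives of the distinct initial exponents form a basis of $V_j$ adapted to $v$. Hence
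\[
\theta_j=\sum_b\#\Gamma_j(b)\exp\Big(-\frac\lambda k\,v(b)\Big).
\]
Put
\[
\Sigma=\sum_b\sum_{\gamma\in\Gamma_k(b)}|\gamma|\exp\Big(-\frac\lambda k\,v(b)\Big).
\]

We first bound $\Sigma$ from above. Let $\g'$ be a basis of $V_k$ with distinct initial exponents $(b_i,\gamma_i)$. Let $v_\epsilon$ be obtained from $v$ by giving each of $\tau_1,\dots,\tau_d$ the weight $\epsilon$. For small $\epsilon\geq0$ we have $a(v_\epsilon)=a(v)+d\epsilon$ and $v_\epsilon(g_i')=v(b_i)+\epsilon|\gamma_i|$. Also
\[
\Phi_k(v_\epsilon,\g')\geq f_k(z)\geq f_k(x)=\Phi_k(v,\g').
\]
So the derivative at $\epsilon=0$ is nonnegative, which says that $\Sigma\leq dk\theta_k/\lambda$.

We next bound $\Sigma$ from below. The part of weight zero in the expansion of a section is its restriction to $Z$. This is pulled back from $W$, so it is a power series in $\tau$ alone. Hence a section that does not vanish on $W$ has initial exponent of the form $(0,\gamma)$, and the cardinality of $B=\Gamma_l(0)$ is the rank in Lemma \ref{lem:restrict}. Products of the $\sigma_i$ show that $\{0,1\}^d\subset\Gamma_n(0)$. With $h=l+n$, multiplication of sections therefore gives
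\[
\Gamma_j(b)+B+\{0,1\}^d\subset\Gamma_{j+h}(b).
\]
Apply Lemma \ref{lem:moment} for each $b$ with $\beta=(1-\eta)eh$. Multiply by $\exp(-\lambda v(b)/k)$, sum over $b$, and use \eqref{eq:theta}:
\[
\Sigma+\frac d2\theta_k\geq d(1-\eta)eh\sum_{1\leq i\leq k/h}\theta_{k-ih}\geq d(1-\eta)^3\frac{ek}{n+1}\theta_k.
\]
The two bounds contradict \eqref{eq:large}. This proves the claim.

\smallskip
\noindent\emph{Step 3. Construction of $G$.} Now let $v$ be the minimizing order at $y_0$. By Step 2, $v(\m_x)>0$. Choose $\sigma\in V_1$ with $\sigma(x)\neq0$. Any two filtrations of a finite-dimensional vector space have a common adapted basis. So there is a basis $\g$ of $V_k$ adapted both to $v$ and to
\[
V_k\supset\sigma V_{k-1}\supset\sigma^2V_{k-2}\supset\cdots.
\]
By Step 1, $\Phi_k(v,\g)=f_k(x)$. Write $g_i=\sigma^{k-k_i}\tilde g_i$ with $\tilde g_i\in V_{k_i}$ and $k_i\geq 0$ minimal. Put
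\[
p_i=\frac1{\theta_k}\exp\Big(-\frac\lambda k\,v(g_i)\Big),\qquad G_0=\frac\lambda k\sum_ip_i\dv(\tilde g_i).
\]
Then $\sum p_i=1$, and $\dv(\tilde g_i)=\dv(g_i)$ near $x$.

Let $w$ be any monomial order at $x$. Apply Lemma \ref{lem:compare}(2) to $v$ and $\epsilon w$. Equality holds at $\epsilon=0$, and differentiating there gives $a(w)\geq w(G_0)$. This applies to every divisor of a log resolution that meets the fiber over $x$, so $(X_0,\Delta+G_0)$ is log canonical at $x$. On the other hand, $r\mapsto\Phi_k(rv,\g)$ has a minimum at $r=1$, which gives $a(v)=v(G_0)$.

The $g_i$ that lie in $\sigma^jV_{k-j}$ form a $v$-adapted basis of that subspace, and $v(\sigma)=0$. By \eqref{eq:theta} with $h=1$,
\[
\sum_ip_i(k-k_i)=\sum_{j=1}^k\frac{\theta_{k-j}}{\theta_k}\geq(1-\eta)^2\frac k{n+1}.
\]
Thus $G_0\sim_{\mathbb R}c_0L$, where $c_0=(e\lambda/k)\sum p_ik_i<c$ by \eqref{eq:parameters}.

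Finally, obtain $G$ from $G_0$ by replacing each coefficient $\lambda p_i/k$ with a slightly smaller positive rational number. Since $(X_0,\Delta)$ is klt, $(X_0,\Delta+G)$ is klt at $x$. Its deficit is at most $v(G_0-G)/v(\m_x)$, which is less than $\delta$ if the change is small enough.
\end{proof}

\section{Frobenius Direct Images in Codimension One}\label{Sec-Frobenius}

From now on $X$ is smooth and projective of dimension $n$, $L$ is ample, and $H=eL$ is as before. Fix a prime divisor $S\subset X$. At a smooth point of $S$ we write $z$ for a local equation of $S$.

Choose models of these data, flat over a finitely generated $\mathbb Z$-subalgebra $R\subset\mathbb C$. A statement holds \emph{for a general reduction} if it holds on the geometric fibers over all closed points of a dense open subset of $\Spec R$. We denote such fibers by $\bar X$ and $\bar S$, and keep the names of line bundles. We may assume that $\bar X$ is smooth, that $\bar X$ and $\bar S$ are integral, and that $H$ is very ample on $\bar X$. The letter $q$ denotes a power of the characteristic, and $F:\bar X\to\bar X$ is the $q$-th power Frobenius. For an ideal $\mathfrak b$, the ideal $\mathfrak b^{[q]}$ is generated by the $q$-th powers of the elements of $\mathfrak b$.

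If $y_1,\dots,y_n$ are regular parameters at a closed point $x\in\bar X$, the ring $\O_x/\m_x^{[q]}$ has one-dimensional socle, spanned by $(y_1\cdots y_n)^{q-1}$. We say that a local section of a line bundle \emph{generates the socle at $x$} if, in a local frame, its class spans this socle. We use the following standard facts.

\begin{rmk}\label{rmk:facts}\leavevmode
\begin{enumerate}
\item For an ideal $\mathfrak b$ on a smooth complex variety and a fixed rational $\mu>0$, the multiplier ideal $\mathcal J(\mathfrak b^\mu)$ reduces to the test ideal $\tau(\mathfrak b^\mu)$ for a general reduction \cite[Theorem 6.8]{HY}.
\item At a smooth point $x$ in positive characteristic, $\tau(\mathfrak b^\mu)\subset\m_x$ if and only if $\mathfrak b^{\lceil\mu q\rceil}\subset\m_x^{[q]}$ for all $q$, or equivalently for all large $q$ \cite[Section 2]{BMS}.
\item For line bundles $M,M'$ on $\bar X$, the sheaf $F_*M$ is locally free of rank $q^n$, with fiber $M\otimes\O_x/\m_x^{[q]}$ at $x$. Duality for $F$ gives
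\[
\mathcal Hom(F_*M,K_{\bar X}+M')\simeq F_*(K_{\bar X}+qM'-M).
\]
In particular $\mathcal Hom(F_*M,\O_{\bar X})$ is an invertible $F_*\O_{\bar X}$-module. The trace map $F_*(K_{\bar X}+qM')\to K_{\bar X}+M'$ is surjective.
\end{enumerate}
\end{rmk}

We first translate Proposition \ref{prop:deficit} into a statement about socles.

\begin{lemma}\label{lem:socle}
Let $c>n$ and let $\theta\in[0,1]$ be rational. There is a constant $C$ such that the following holds for a general reduction, all large $q$, and all closed points $x$ in a dense open subset of $\bar S$. There are integers $b,i$ and a section $\psi\in H^0(\bar X,bL)$ such that
\[
0\leq b\leq cq,\qquad\min\{\theta q,q-1\}\leq i\leq\theta q+C,
\]
and $z^i\psi$ generates the socle at $x$.
\end{lemma}

\begin{proof}
Assume first that $\theta<1$. Choose a complex point $x_0\in S$ that maps to the generic point of the model $S_R$. This is possible because $\mathbb C$ has infinite transcendence degree over $R$. Choose a rational $\delta>0$ with $c-e\delta>n$. Apply Proposition \ref{prop:deficit} at $x_0$ with $X_0=X\setminus\operatorname{Sing}S$ and $\Delta=\theta S$. We get $G\sim_{\mathbb Q}c'L$, with $c'+e\delta<c$, such that $\theta S+G$ is klt at $x_0$ and has deficit less than $\delta$.

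Choose $r\geq 1$ such that $r\theta$, $r\delta$ and $rc'$ are integers and $rG=\dv(g)$ for some $g\in H^0(X,rc'L)$. Let $\mathfrak b$ be the locally principal ideal $(z^{r\theta}g)$. Then
\[
\mathcal J(\mathfrak b^\mu)\not\subset\m_{x_0}\ \text{ for some rational }\mu>\frac1r,
\qquad
\mathcal J\big((\mathfrak b\,\m_{x_0}^{r\delta})^{1/r}\big)\subset\m_{x_0}.
\]
The point $x_0$ and the section $g$ are defined over a finitely generated $R$-subalgebra $R'\subset\mathbb C$. By Remark \ref{rmk:facts}(1), after localizing $R'$ the two displayed statements hold for test ideals on all closed fibers. The morphism $x_0:\Spec R'\to S_R$ is dominant, so its image contains a dense open subset. Therefore, for a general reduction, each closed point $x$ in a dense open subset of $\bar S$ is a specialization of $x_0$. The corresponding specialization of $g$ satisfies
\[
\tau(\mathfrak b^\mu)\not\subset\m_x,\qquad\tau\big((\mathfrak b\,\m_x^{r\delta})^{1/r}\big)\subset\m_x.
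\]

Put $\ell=\lceil q/r\rceil$, and take $q$ so large that $\ell\leq\mu q$ and $r\ell(c'+e\delta)\leq cq$. These conditions do not involve $x$. By Remark \ref{rmk:facts}(2), $\mathfrak b^\ell\m_x^{r\delta\ell}\subset\m_x^{[q]}$. On the other hand, $\mathfrak b^\ell\not\subset\m_x^{[q]}$. For otherwise, since $\mathfrak b$ is principal at $x$, we would have $\mathfrak b^{\lceil\mu qq'\rceil}\subset\mathfrak b^{\ell q'}\subset\m_x^{[qq']}$ for every power $q'$ of the characteristic, and so $\tau(\mathfrak b^\mu)\subset\m_x$.

Choose sections $\sigma_1,\dots,\sigma_n$ of $H$ that give regular parameters at $x$. Let $\sigma^\gamma$ be a monomial in them of maximal degree such that $\mathfrak b^\ell\sigma^\gamma\not\subset\m_x^{[q]}$. Then $|\gamma|<r\delta\ell$, and by maximality $z^{r\theta\ell}g^\ell\sigma^\gamma$ generates the socle. So we may take $\psi=g^\ell\sigma^\gamma$, $i=r\theta\ell$ and $C=r$.

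Now let $\theta=1$, and take $i=q-1$. If $n=1$, take $\psi=1$. If $n\geq2$, apply Proposition \ref{prop:deficit} to $(S,L|_S)$ at $x_0$, with $\Delta=0$ on the smooth locus of $S$. Choose $r$ so large that $g$ lifts to $X$. The argument above, carried out on the smooth locus of $S$, gives a section $\psi=g^\ell\sigma^\gamma$ on $\bar X$ whose restriction generates the socle of $\O_{\bar S,x}/\m_{\bar S,x}^{[q]}$. Multiplication by $z^{q-1}$ embeds this module in $\O_{\bar X,x}/\m_x^{[q]}$. Hence $z^{q-1}\psi$ generates the socle at $x$.
\end{proof}

The next proposition passes from the socle to the whole ring.

\begin{prop}\label{prop:Frobenius}
Let $c>n$. For a general reduction and all large $q$, with $m=\lceil cq\rceil$, the map
\[
H^0(\bar X,mL)\longrightarrow mL\otimes\O_x/\m_x^{[q]}
\]
is surjective for a general point $x\in\bar S$. Equivalently, $F_*(mL)$ is generated by its global sections at the generic point of $\bar S$.
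\end{prop}

\begin{proof}
We first show that for large $q$,
\begin{equation}\label{eq:all-j}
\begin{gathered}
\text{for each $0\leq j\leq q-1$ and general $x\in\bar S$, there is $\psi\in H^0(\bar X,mL)$}\\
\text{such that $z^j\psi$ generates the socle at $x$.}
\end{gathered}
\end{equation}
Before reducing, choose $c_1$ with $n<c_1<c$ and a section $\zeta\in H^0(X,e'L)$, for some $e'$, that vanishes to order exactly one along $S$. Choose an integer $N\geq 1$ with $e'/N<c-c_1$. Apply Lemma \ref{lem:socle} with $c_1$ to the finitely many numbers $\theta=0,1/N,\dots,1$, and let $C$ be the largest of the constants.

Given $j$, take the smallest of these $\theta$ with $\theta q\geq j$. The lemma gives $i$ and $\psi_0$ such that $z^i\psi_0$ generates the socle and $0\leq i-j\leq q/N+C$. Then $\zeta^{i-j}\psi_0$ is a section of $bL$ with
\[
b\leq c_1q+e'(q/N+C).
\]
For large $q$ the difference $m-b$ is large, so $(m-b)L$ is globally generated. Multiplying by a section of $(m-b)L$ that does not vanish at $x$ proves \eqref{eq:all-j}.

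Now fix $q$, put $\mathcal G=F_*(mL)$, and let $\xi$ be the generic point of $\bar S$. Suppose that the global sections do not generate $\mathcal G_\xi$. By Nakayama's lemma, there is a surjective $\O_\xi$-linear map $\varphi:\mathcal G_\xi\to\O_\xi$ that sends every global section into $z\O_\xi$. By Remark \ref{rmk:facts}(3), $\operatorname{Hom}(\mathcal G_\xi,\O_\xi)$ is free of rank one over the discrete valuation ring $F_*\O_\xi$. Hence
\[
\varphi(\,\cdot\,)=\varphi_0(z^j\,\cdot\,)
\]
for some generator $\varphi_0$ and some $j\geq0$. Since $\varphi$ is surjective, $j\leq q-1$.

There is an open neighborhood $U$ of $\xi$ on which $z$ defines $\bar S$, $\varphi_0$ generates $\mathcal Hom(\mathcal G,\O_{\bar X})$, and $\varphi_0(z^j\psi)$ vanishes along $\bar S$ for every global section $\psi$. Take $x\in\bar S\cap U$ and $\psi$ as in \eqref{eq:all-j}. Every linear form on the fiber of $\mathcal G$ at $x$ is induced by $\varphi_0(h\,\cdot\,)$ for some $h\in\O_x$. Since $z^j\psi$ lies in the socle, $hz^j\psi$ is a scalar multiple of $z^j\psi$ in that fiber. As $\varphi_0(z^j\psi)$ vanishes at $x$, every linear form kills $z^j\psi$. But $z^j\psi$ is nonzero in the fiber, a contradiction.
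\end{proof}

\section{Jets and Sections of Adjoint Line Bundles}\label{Sec-proof}

The passage from Frobenius powers of $\m_x$ to jets of adjoint bundles, by means of the trace map, follows Musta\c t\u a and Schwede \cite{MS}.

\begin{theorem}\label{thm:jets}
Let $X$ be a smooth complex projective variety of dimension $n$, $L$ an ample line bundle, and $s\geq0$ an integer. For every integer $t\geq n(s+1)+1$, the closed set of points at which $K_X+tL$ does not separate $s$-jets has codimension at least two.
\end{theorem}

\begin{proof}
This set is the degeneracy locus of the map from $H^0(K_X+tL)\otimes\O_X$ to the bundle of $s$-jets of $K_X+tL$. Suppose that it contains a prime divisor $S$. After localizing $R$, the formation of $H^0(K_X+tL)$ commutes with base change. So for a general reduction, $K_{\bar X}+tL$ separates $s$-jets at no point of $\bar S$.

Choose $c>n$ with $(s+1)c<t$. Take a general reduction, a large $q$, and $m$ and $x\in\bar S$ as in Proposition \ref{prop:Frobenius}. Put $\mathfrak q=\m_x^{[q]}$, and trivialize $L$ and $K_{\bar X}$ near $x$. Choose sections $\sigma_1,\dots,\sigma_n$ of $H$ whose germs $y_1,\dots,y_n$ are regular parameters at $x$. Choose $\psi_i\in H^0(mL)$ congruent to $y_i^{q-1}$ modulo $\mathfrak q$. The germ of $\sigma_i\psi_i$ lies in $y_i^q+\m_x\mathfrak q$. By Nakayama's lemma, these $n$ sections of $mL+H$ generate $\mathfrak q$.

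Let $0\leq j\leq s$. The module $\mathfrak q^j/\mathfrak q^{j+1}$ is generated over $\O_x/\mathfrak q$ by products of $j$ of the $\sigma_i\psi_i$, and $H^0(mL)$ surjects onto $\O_x/\mathfrak q$. So every element of $\mathfrak q^j/\mathfrak q^{j+1}$ is represented by a global section of $(j+1)mL+jH$. Since $(s+1)c<t$, the line bundle
\[
K_{\bar X}+qtL-(j+1)mL-jH
\]
is globally generated for large $q$. Multiplying by one of its sections that does not vanish at $x$, we see that every element of $\mathfrak q^j/\mathfrak q^{j+1}$ is represented by a global section of $K_{\bar X}+qtL$. As this holds for all $j\leq s$, the map
\[
H^0(K_{\bar X}+qtL)\longrightarrow(K_{\bar X}+qtL)\otimes\O_x/\mathfrak q^{s+1}
\]
is surjective.

Now $\mathfrak q^{s+1}=(\m_x^{s+1})^{[q]}$, so the target is $F_*(K_{\bar X}+qtL)\otimes\O_x/\m_x^{s+1}$. The trace $F_*(K_{\bar X}+qtL)\to K_{\bar X}+tL$ is a surjective map of sheaves. Therefore the traces of global sections surject onto $(K_{\bar X}+tL)\otimes\O_x/\m_x^{s+1}$. So $K_{\bar X}+tL$ separates $s$-jets at $x\in\bar S$, a contradiction.
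\end{proof}

\begin{cor}\label{cor:Seshadri}
One has $\varepsilon(L;x)\geq1/n$ for all $x$ outside a countable union of subvarieties of codimension at least two.
\end{cor}

\begin{proof}
Outside such a union, $M_s=K_X+(n(s+1)+1)L$ separates $s$-jets at $x$ for all $s\geq1$. Let $C$ be a curve through $x$. The sections of $M_s\otimes\m_x^s$ generate that sheaf at $x$, so one of them does not vanish on $C$. Hence $M_s\cdot C\geq s\mult_xC$. Divide by $s$ and let $s\to\infty$.
\end{proof}

\begin{theorem}\label{thm:Riemann}
Let $X$ be a smooth complex projective variety of dimension $n$ and $L$ an ample line bundle. For every line bundle $D$ on $X$,
\[
h^0(K_X+D)\geq\frac{\vol(D-nL)}{n!}.
\]
In particular, $h^0(K_X+tL)\geq(t-n)^nL^n/n!$ for all integers $t\geq n$.
\end{theorem}

\begin{proof}
We may assume that $D-nL$ is big. Choose a rational $c>n$ such that $D-cL$ is big, and any prime divisor $S$. Take a reduction for which Proposition \ref{prop:Frobenius} holds and $h^0(K_{\bar X}+D)=h^0(K_X+D)$. For large $q$ and $m=\lceil cq\rceil$, the bundle $F_*(mL)$ is generically generated by global sections. So there is a map $\O_{\bar X}^{\oplus q^n}\to F_*(mL)$ that is an isomorphism at the generic point. Applying $\mathcal Hom(\,\cdot\,,K_{\bar X}+D)$ and Remark \ref{rmk:facts}(3), we obtain an injection
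\[
F_*(K_{\bar X}+qD-mL)\hookrightarrow(K_{\bar X}+D)^{\oplus q^n}.
\]
Take global sections and use upper semicontinuity of $h^0$:
\[
q^n\,h^0(X,K_X+D)\geq h^0(\bar X,K_{\bar X}+qD-mL)\geq h^0(X,K_X+qD-mL).
\]
The divisor $K_X+qD-mL$ differs from $q(D-cL)$ by one of finitely many fixed $\mathbb Q$-divisors. Hence the right side is $q^n\vol(D-cL)/n!+o(q^n)$ (see \cite[Section 2.2.C and Example 11.4.7]{Laz}). Letting $q\to\infty$ gives $h^0(K_X+D)\geq\vol(D-cL)/n!$. Now let $c\to n$ and use the continuity of the volume.
\end{proof}

\begin{cor}\label{cor:Fukuma}
Let $d=L^n$ and let $t\geq n+1$ be an integer.
\begin{enumerate}
\item If $d\geq n!$, or if $(t-n)\log d\geq n(n-1)/2$, then $h^0(K_X+tL)\geq\binom{t-1}{n}$.
\item In all cases, $h^0\big(K_X+(t+\lfloor n/2\rfloor)L\big)\geq d\binom{t-1}{n}$.
\end{enumerate}
\end{cor}

\begin{proof}
The ratio of $\binom{t-1}{n}$ to $(t-n)^n/n!$ is $\prod_{i=0}^{n-1}\big(1+\frac{i}{t-n}\big)$. This is at most $n!$, and at most $\exp\big(\frac{n(n-1)}{2(t-n)}\big)$, which proves (1). For (2), the inequality of arithmetic and geometric means gives
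\[
\prod_{i=1}^n(t-i)\leq\Big(t-\frac{n+1}2\Big)^n\leq\big(t+\lfloor n/2\rfloor-n\big)^n.\qedhere
\]
\end{proof}

\begin{rmk}
On $(\mathbb P^n,\O(1))$, separation of $s$-jets requires $t\geq n+s+1$. So for each fixed $s$ the bound in Theorem \ref{thm:jets} has the optimal order of growth in $n$. For $s=1$ it says that $|K_X+(2n+1)L|$ defines an immersion outside codimension two. The same example has $h^0(K_X+nL)=0$, so in Theorem \ref{thm:Riemann} the coefficient $n$ of $L$ cannot be replaced by any smaller real number.
\end{rmk}

\end{document}
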